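\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand\R{\mathbb{R}}
\newcommand\g{\mathfrak{g}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\eps{\varepsilon}
\newcommand\sL{\sqrt{L}\,}
\newcommand\ad{\operatorname{ad}}
\newcommand\supp{\operatorname{supp}}
\newcommand\head[1]{\par\medskip\noindent{\bf #1}\quad}
\newcommand\done{\quad\hbox{\vrule width 4pt height 6pt depth 0pt}\par\medskip}

\begin{document}
\title{The Method of Confinement for $\cos\left(t\sqrt L\,\right)$ and\\
Spectral Multipliers below the Homogeneous Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A classical way of studying functions of a non-negative operator $L$ is to write them as superpositions of the wave propagators $\cos(t\sL)$ and to use the finite speed of propagation \cite{CGT}. When $L$ is a sum of squares of non-commuting vector fields, the propagator is hard to compute. Kannai \cite{K} represented it by a limit involving long products of cosines, and pointed out the difficulty of evaluating this limit even on the Heisenberg group. Closed formulas exist in a few models \cite{GHK}. Our aim is to show that a long product of cosines can be used without being evaluated. By inserting cut-offs between its factors we confine the wave to horizontal paths which obey a conservation law, and these paths reach only a small part of the ball of radius $t$. It follows that the multiplier theorem of Christ and of Mauceri and Meda is not sharp on any non-commutative stratified group.

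Let $G$ be a stratified Lie group of step $r\ge2$. Thus $G$ is simply connected, and its Lie algebra is $\g=V_1\oplus\cdots\oplus V_r$, with $[V_1,V_j]=V_{j+1}$, $V_r\ne0$ and $V_{r+1}=0$. Let $X_1,\ldots,X_q$ be any basis of $V_1$, regarded as left-invariant vector fields, and put
$$L=-(X_1^2+\cdots+X_q^2),\qquad d=\dim G,\qquad Q=\sum_j j\dim V_j,\qquad m=\dim V_r .$$
Fix $\eta\in C_c^\infty((1/2,2))$ with $\sum_j\eta(2^{-j}\lambda)=1$ for $\lambda>0$. The Mihlin--H\"ormander threshold $\varsigma(L)$ is the infimum of those $s$ for which the weak type $(1,1)$ bound and the $L^p$ bounds, $1<p<\infty$, of $F(\sL)$ are controlled by $\sup_{a>0}\|\eta F(a\,\cdot)\|_{H^s}$. One has
\begin{equation}
d/2\le\varsigma(L)\le Q/2 .\tag{1.1}
\end{equation}
The upper bound is due to Christ \cite{C} and Mauceri and Meda \cite{MaM}, and the lower bound to Martini, M\"uller and Nicolussi Golo \cite{MMN}. On Heisenberg groups $\varsigma(L)=d/2$ \cite{He,MS1}. Martini and M\"uller \cite{MM2} proved that $\varsigma(L)<Q/2$ in step two, and asked whether their theorem extends to higher step. There the bound $Q/2$ has been improved only for particular groups \cite{HZ,M1,HY}. For the wave equation, sharp $L^p$ estimates are known on Heisenberg type and M\'etivier groups \cite{MS2,MSe,MM3}. On a general group the available estimate loses $Q|1/p-1/2|+\eps$ derivatives (see \cite{MM3}).

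Section~2 describes the method. In Section~3 we apply it to groups with a commutative subgroup of codimension one, and find that $\varsigma(L)=d/2$ (Theorem~3.1). Such groups exist in every step. The Engel group, recently treated by Han and Yang \cite{HY} through a detailed study of quartic oscillators, is one of them. To our knowledge, the threshold was not known on any group of step four or more.

Section~4 contains the main result (Theorem~4.1). Its simplest consequence is that, on \emph{every} non-commutative stratified group,
\begin{equation}
\varsigma(L)\le\frac{Q-\min(m,4)}2\le\frac{Q-1}2\ ,\tag{1.2}
\end{equation}
and that for $1\le p\le\infty$
\begin{equation}
\sup_t\big\|(1+t^2L)^{-\alpha/2}\cos(t\sL)\big\|_{p\to p}<\infty
\quad\hbox{if }\ \alpha>\big(Q-\min(m,4)\big)\Big|\frac1p-\frac12\Big| .\tag{1.3}
\end{equation}
This answers the question of Martini and M\"uller. As a bound of the form $(Q-c)/2$ valid for all groups, $(Q-1)/2$ is best possible, since it is attained on the Heisenberg groups. The uniform gain appears to be new even in step two.

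Section~5 gives examples. In step two we obtain $\varsigma(L)=d/2$ whenever $m\le4$ or $d\le8$, where $m\le2$ or $d\le7$ was needed in \cite{MM1}. We also obtain it for all two-step groups of constant rank, and for generic two-step groups with $q\ge m+\sqrt{2m}$. We do not determine $\varsigma(L)$ on every group, and we prove no endpoint estimates.

The estimate (1.3) and its refinements hold also for $\sin(t\sL)/(t\sL)$, with $\alpha-1$ in place of $\alpha$ in the operator. The proof is the same.

\section{The method of confinement}

Give $\g$ an inner product for which the layers are orthogonal and the $X_j$ are orthonormal. A Lipschitz curve is \emph{horizontal} if its velocity, translated on the left to the identity, lies in $V_1$. The lengths of such curves define the Carnot--Carath\'eodory distance, and $|g|$ is the distance from $g\in G$ to the identity. The dilation $\delta_a$ acts as $a^j$ on $V_j$ and multiplies Haar measure by $a^Q$. For a set $E$, $|E|$ is its (outer) measure. The kernel $K_F$ is defined by $F(\sL)f=f*K_F$, so that $K_{F(\cdot/a)}=a^QK_F\circ\delta_a$.

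We use two known facts. First, the support of $\cos(t\sL)f$ lies within distance $|t|$ of the support of $f$ \cite{Me,Si}. Second, $K_F$ is a Schwartz function if $F$ is the restriction of an even function in $C_c^\infty(\R)$ \cite{Hu}.

Call a number $D\ge1$ \emph{admissible} if for every $s>D/2$ there are $\eps>0$ and $C$ such that
\begin{equation}
\int_G|K_F(g)|(1+|g|)^\eps dg\le C\|F\|_{H^s}\qquad\hbox{whenever }\supp F\subset[1/2,2].\tag{2.1}
\end{equation}
Elements of $H^s$ are identified with their continuous representatives. The following consequences are standard.

\head{Proposition~2.1}{\em If $D$ is admissible, then $\varsigma(L)\le D/2$. Moreover, the operators $(1+t^2L)^{-\alpha/2}\cos(t\sL)$ are uniformly bounded on $L^p(G)$ if $1\le p\le\infty$ and $\alpha>D|1/p-1/2|$.}

\head{Proof.}Fix $\chi_1\in C_c^\infty((0,\infty))$ equal to $1$ on $[1/4,6]$, and put $\phi_1=K_{\chi_1}$. Let $s>D/2$, and suppose that the functions $F_j=\eta F(2^j\cdot)$ are bounded in $H^s$. Since $K_{F_j}=\phi_1*K_{F_j}*\phi_1$, a left or right translation by $g'$ changes $K_{F_j}$ by $O(|g'|)$ in $L^1$. Together with (2.1), this shows that it changes $2^{jQ}K_{F_j}\circ\delta_{2^j}$ by at most $C\min\{2^j|g'|,(2^j|g'|)^{-\eps}\}$ in $L^1(|g|>2|g'|)$. Summing over $j$ we get H\"ormander's condition for $F(\sL)$ and its adjoint. The first assertion follows from Calder\'on--Zygmund theory \cite{CW}.

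For the second we may take $t=1$. For $j\ge1$ the function $\eta(\lambda)(1+4^j\lambda^2)^{-\alpha/2}\cos(2^j\lambda)$ is $O(2^{-j\alpha})$ uniformly and $O(2^{j(s-\alpha)})$ in $H^s$. By interpolation, the corresponding operator has $L^p$ norm $O(2^{j(2s|1/p-1/2|-\alpha)})$. This is summable if $s$ is close to $D/2$. The remaining low frequency part has a Schwartz kernel.\done

Fix $\chi\in C_c^\infty((1/4,3))$ equal to $1$ on $[1/2,2]$, and consider the waves
$$v_n=\cos(n\sL)\phi,\qquad\phi=K_\chi,\qquad n=0,1,2,\ldots$$
By finite propagation speed, for every $N$,
\begin{equation}
\|v_n\|_{L^2(|g|>R)}\le\|\phi\|_{L^2(|g|>R/2)}\le C_NR^{-N}\qquad(R\ge2n,\ R\ge1).\tag{2.2}
\end{equation}
Let $P$ be a left-invariant and $\widetilde P$ a right-invariant differential operator. From $v_n=v_n*\phi_1$ we get $P\widetilde Pv_n=(\cos(n\sL)\widetilde P\phi)*P\phi_1$, so that
\begin{equation}
\|P\widetilde Pv_n\|_2\le\|\widetilde P\phi\|_2\|P\phi_1\|_1\qquad\hbox{for all }n.\tag{2.3}
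\end{equation}
This will be our conservation law. By a \emph{packet of degree} $t\ge2$ we mean a function
$$F(\lambda)=\chi(\lambda)\sum_{0\le n\le t}c_n\cos n\lambda,\qquad\sum|c_n|^2\le1 .$$
For a packet, $K_F=\sum c_nv_n$ and $\|F\|_{L^2(\R)}\le C$.

\head{Proposition~2.2}{\em Let $D\ge1$. Suppose that for every $\eps>0$, all large $t$ and all packets $F$ of degree $t$,
\begin{equation}
\|K_F\|_{L^1(|g|\le2t)}\le C_\eps t^{D/2+\eps}.\tag{2.4}
\end{equation}
Then $D$ is admissible.}

\head{Proof.}For bounded $t$, (2.4) is trivial. Using (2.2) and the Schwarz inequality on dyadic shells, we see that for a packet the left hand side of (2.1) is $O(t^{D/2+2\eps})$. Now expand a function $F\in H^s$, supported in $[1/2,2]$, in a cosine series on $[0,\pi]$. Then $F=\chi F$ is a uniformly convergent sum of packets of degrees $t=2,4,8,\ldots$, with coefficients $O(t^{-s}\|F\|_{H^s})$. Hence (2.1) holds if $s>D/2+2\eps$.\done

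The next proposition says that a wave which stays in a region $\Gamma$ has to travel inside $\Gamma$. Chebyshev polynomials serve as discrete wave propagators, as in \cite{Ca}.

\head{Proposition~2.3}{\em Let $S\subset G$ be compact and $\Gamma\subset G$ closed. Let $E$ be the set of endpoints of the horizontal curves of length at most $t$ which start in $S$ and stay within distance $1$ of $\Gamma$. Then for $f\in L^2(G)$ and integers $0\le n\le t$,
$$\|\cos(n\sL)f\|_{L^2(G\setminus E)}\le\|f\|_{L^2(G\setminus S)}+(1+t^2)\max_{k=0,\ldots,n}\|\cos(k\sL)f\|_{L^2(G\setminus\Gamma)} .$$}

\head{Proof.}Denote the maximum by $\vartheta$. Let $\Pi$ be multiplication by $1_\Gamma$, and put $A=\Pi\cos(\sL)\Pi$. This is a self-adjoint contraction. Set
$$w_k=\Pi\cos(k\sL)f,\qquad y_k=\Pi\cos(\sL)(1-\Pi)\cos(k\sL)f .$$
Then $\|y_k\|_2\le\vartheta$, and the addition formula for the cosine gives
$$w_1=Aw_0+y_0,\qquad w_{k+1}=2Aw_k-w_{k-1}+2y_k .$$
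In terms of the Chebyshev polynomials $\mathcal T_k$, $\mathcal U_k$ of the first and second kinds (with $\mathcal U_{-1}=0$), the solution is
$$w_n=\mathcal T_n(A)\Pi f+\mathcal U_{n-1}(A)y_0+2\sum_{k=1}^{n-1}\mathcal U_{n-1-k}(A)y_k .$$
On $[-1,1]$ we have $|\mathcal T_k|\le1$ and $|\mathcal U_k|\le k+1$. Hence
$$\|\cos(n\sL)f-\mathcal T_n(A)\Pi(1_Sf)\|_2\le\|f\|_{L^2(G\setminus S)}+(1+n^2)\vartheta .$$
By finite propagation speed, every point in the support of $A^k\Pi(1_Sf)$ is reached from $S\cap\Gamma$ by $k$ steps of length at most $1$ between points of $\Gamma$. Joining consecutive points by shortest curves, we see that $\mathcal T_n(A)\Pi(1_Sf)$ vanishes off $E$.\done

A family of functions depending on $t$ will be called \emph{negligible off} $E$ if its norms in $L^2(G\setminus E)$ are $O(t^{-N})$ for every $N$. The constants may depend on $N$ and on a fixed $\eps>0$, but not on the other parameters.

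Let $\fa$ be a commutative ideal of $\g$, invariant under the dilations, and let $\fb$ be its orthogonal complement. We use the coordinates $g=\exp u\exp z$, with $u\in\fa$ and $z\in\fb$, in which Haar measure is $du\,dz$. A hat denotes the Fourier transform in $u$, with dual variable $\mu\in\fa^*$, and $\psi(U)$ denotes the Fourier multiplier $\psi(\mu)$. Translations in $u$ are left translations of $G$, so $\psi(U)$ commutes with all functions of $L$. For compact $\Omega\subset\fa^*$ put
$$\Omega^*=\{\mu\circ\delta_a:\ \mu\in\Omega,\ 1\le a\le2\}.$$

\head{Proposition~2.4}{\em Let $|\psi|\le1_\Omega$, and suppose that $\psi(U)v_n$ is negligible off $E$ for $0\le n\le t$. Then for packets $F$ of degree $t$ and every $N$,
\begin{equation}
\|\psi(U)K_F\|_{L^1(|g|\le2t)}\le C\big(|E|\,|\Omega^*|\big)^{1/2}+O(t^{-N}).\tag{2.5}
\end{equation}}

\head{Proof.}The function $\psi(U)K_F$ is negligible off $E$. By the Schwarz inequality it suffices to show that $\|1_\Omega(U)K_F\|_2^2\le C|\Omega^*|$. Put $f=1_{\Omega^*}(U)\phi_1$. Since $\widehat\phi_1$ is a Schwartz function, $\|f\|_2^2\le C|\Omega^*|$. For $1\le a\le2$, homogeneity gives
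$$\|1_\Omega(U)K_F\|_2^2\le a^{-Q}\|1_{\Omega^*}(U)K_{F(\cdot/a)}\|_2^2\le\|F(\sL/a)f\|_2^2 .$$
Integrate in $a$ (a device used also in \cite{HY}). The spectral theorem finishes the proof, because $\int_1^2|F(\lambda/a)|^2da\le8\|F\|_2^2$ for all $\lambda\ge0$.\done

\section{The case of a commutative subgroup of codimension one}

\noindent{\bf Theorem~3.1}\quad{\em If $\g$ has a commutative subalgebra $\fa$ of codimension one, then $d$ is admissible. In particular, $\varsigma(L)=d/2$.}

\head{Proof.}A subalgebra of codimension one in a nilpotent Lie algebra is an ideal and contains $[\g,\g]$. Thus $\fa=\fa_0\oplus\cdots\oplus\fa_{r-1}$, where $\fa_0=\fa\cap V_1$ and $\fa_j=V_{j+1}$ for $j\ge1$. Note that
$$\sum_j\dim\fa_j=d-1,\qquad\sum_jj\dim\fa_j=Q-d .$$
Let $X\in V_1$ be a unit vector orthogonal to $\fa$. Write $g=\exp u\exp(xX)$, and decompose $u=(u_j)$ and $\mu=(\mu_j)$ according to the $\fa_j$. Then $X=\partial_x$, and $Y\in\fa_0$ acts as the $u$-derivative in the direction $e^{x\ad X}Y$. Hence, along a horizontal curve of unit speed,
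\begin{equation}
|\dot x|\le1,\qquad|\dot u_j|\le C|x|^j .\tag{3.1}
\end{equation}
Consider the polynomial, with values in $\fa_0^*$,
$$P_\mu(x)=\sum_{j=0}^{r-1}\frac{x^j}{j!}\,\mu_j\circ(\ad X)^j .$$
It is not identically zero if $\mu\ne0$, since $(\ad X)^j$ maps $\fa_0$ onto $\fa_j$. Applying (2.3) to the powers of the fields $Y\in\fa_0$, we get
\begin{equation}
\big\||P_\mu(x)|^N\widehat v_n\big\|_2\le C_N .\tag{3.2}
\end{equation}

Fix $0<\eps<1$, let $t$ be large, and put $\Lambda=t^\eps$. For $\ell\ge1$ set $\mu^\ell=(\ell^j\mu_j/\Lambda)_j$, so that $P_\mu(x)=\Lambda P_{\mu^\ell}(x/\ell)$. Choose $\zeta\in C_c^\infty(\fa^*)$ with $0\le\zeta\le1$ and $\zeta=1$ near $0$. The function $\zeta(\mu)-\zeta((2^j\mu_j)_j)$ has compact support not containing $0$. For every $\mu\ne0$ there is a number $a\in[2,3]$ such that $P_\mu(a)$ and $P_\mu(-a)$ are both non-zero. So a partition of unity splits this function into finitely many $\zeta_i\in C_c^\infty$, with $|\zeta_i|\le1$, such that for some $a_i\in[2,3]$ and $c>0$
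\begin{equation}
|P_\mu(y)|\ge c\qquad\hbox{if }\ \mu\in\supp\zeta_i,\quad\big||y|-a_i\big|\le c .\tag{3.3}
\end{equation}
Let $\ell_0\in[\Lambda^{1/r},2\Lambda^{1/r})$ and $\ell_1\in[t,2t)$ be powers of $2$. With $\ell$ running over powers of $2$,
\begin{equation}
1=\big(1-\zeta(\mu^{\ell_0})\big)+\sum_{\ell_0\le\ell<\ell_1}\sum_i\zeta_i(\mu^\ell)+\zeta(\mu^{\ell_1}).\tag{3.4}
\end{equation}
The first term is supported where $|\mu|\ge c'\Lambda^{1/r}$. It makes $\phi$, and hence all the $v_n$, negligible on the whole of $G$.

Let $\psi(\mu)=\zeta_i(\mu^\ell)$. The operator $\psi(U)$ is convolution in $u$ with a fixed Schwartz function, rescaled in $L^1$ to the lengths $\ell^j/\Lambda$. As $\ell\ge t^{\eps/r}$, the function $\psi(U)\phi$ is negligible off
$$S=\{|x|\le\ell,\ |u_j|\le t\ell^j\hbox{ for all }j\}.$$
By (3.2) and (3.3), all the $\psi(U)v_n$ are negligible off $\Gamma=\{\,||x|-a_i\ell|\ge c\ell\,\}$. For large $t$ we have $c\ell>1$. A curve which stays within distance $1$ of $\Gamma$ then cannot cross the hypersurfaces $|x|=a_i\ell$. By Proposition~2.3 and (3.1), the functions $\psi(U)v_n$, $n\le t$, are negligible off
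$$E=\{|x|\le3\ell,\ |u_j|\le Ct\ell^j\hbox{ for all }j\}.$$
The same holds for the last term in (3.4), with $\ell=\ell_1$; here we simply take $\Gamma=G$.

In both cases let $\Omega=\supp\psi$. Then $\Omega^*\subset\{|\mu_j|\le C\Lambda\ell^{-j}\hbox{ for all }j\}$, and
$$|E|\,|\Omega^*|\le C\ell\,t^{d-1}\ell^{Q-d}\cdot\Lambda^{d-1}\ell^{-(Q-d)}=C\ell\,(t\Lambda)^{d-1}.$$
Summing (2.5) over $\ell\le2t$ gives $\|K_F\|_{L^1(|g|\le2t)}\le Ct^{d/2}\Lambda^{(d-1)/2}$. Since $\eps$ is arbitrary, $d$ is admissible by Proposition~2.2. The last assertion follows from Proposition~2.1 and the lower bound in (1.1).\done

\section{The general case}

Now let $G$ be arbitrary, and take $\fa=V_r$ and $\fb=V_1\oplus\cdots\oplus V_{r-1}$. Since $\fa$ is central, $g=\exp(z+u)$. Denote by $x$ the $V_1$-component of $z$. We use orthonormal coordinates $u_1,\ldots,u_m$ in $V_r$, dual coordinates $\mu_1,\ldots,\mu_m$, and the norm $|\mu|=\max|\mu_k|$. Extend $\mu\in V_r^*$ by zero on $\fb$, and define
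$$B_\mu:\fb\to\fb^*,\qquad B_\mu z=\mu([z,\cdot\,]),\qquad\rho=\min_{\mu\ne0}\operatorname{rank}B_\mu .$$
The map $B_\mu$ is skew-symmetric. For $\mu\ne0$ it does not vanish on $V_1$, because $[V_1,V_{r-1}]=V_r$. Hence $\rho\ge2$.

\head{Theorem~4.1}{\em Let $G$ be a stratified group of step $r\ge2$.

\noindent{\rm(i)} The number $Q-\min(m,\rho+2)$ is admissible.

\noindent{\rm(ii)} If $q=2$, or if the rank of $B_\mu|_{V_1}$ is the same for all $\mu\ne0$, then $Q-m$ is admissible.}

\medskip
By Proposition~2.1, part (i) implies (1.2) and (1.3).

We shall see that the part of the wave with central frequency $\mu$ stays near the kernel of $B_\mu|_{V_1}$. After rescaling, this leads to the following sets. Let $E_h(\mu)$ be the set of endpoints of the horizontal curves of length at most $1$ which start at a point $\exp u^0$, with $u^0\in V_r$ and $|u^0|\le h$, and along which
\begin{equation}
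|B_\mu x|\le h .\tag{4.1}
\end{equation}
Let $R_h(\mu)$ be the supremum of $|u|$ on $E_h(\mu)$; clearly $R_h(\mu)\ge h$. We show that $R_h(\mu)$ is rarely much larger than $h$ (Proposition~4.4). We then show that even the union of the sets $E_h(\mu)$ over all unit $\mu$ is small (Proposition~4.5).

Until the proof of the theorem, $M\ge2$ is an arbitrary fixed number, $|\mu|\le M$ and $0<h,\beta\le M$. Constants may depend on $M$. We write $\lambda_h=\log(2+1/h)$.

We need three properties of semialgebraic sets \cite[Chapters~3, 6, 7]{D}. A semialgebraic family of non-empty sets has a semialgebraic selection. A semialgebraic map on $\Sigma\subset\R^n$ is $C^2$ on an open subset of $\R^n$ which is contained in $\Sigma$ and has full measure in it. In a semialgebraic family of sets, the number of connected components is bounded.

The last property is used as in quantitative Sard theory \cite{YC}. Let $\Sigma\subset\R^n$ and $f=(f_1,\ldots,f_n):\Sigma\to\R^n$ be semialgebraic, jointly with the parameters $h,\beta$. Suppose that $h\le f_i\le C$ for $i\le k$, and that $|f_i|\le\tau_i$ for $i>k$. Then, uniformly in the parameters,
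\begin{equation}
\int_\Sigma|d\log f_1\wedge\cdots\wedge d\log f_k\wedge df_{k+1}\wedge\cdots\wedge df_n|\le C\lambda_h^k\,\tau_{k+1}\cdots\tau_n .\tag{4.2}
\end{equation}
Indeed, a point where the Jacobian of $f$ is non-zero is isolated in its fibre. Each fibre contains a bounded number of such points, and (4.2) follows from the area formula.

We also need an algebraic inequality. Let $1\le j\le r-1$, let $w_1,\ldots,w_j\in V_1$ be unit vectors, and let $W\in V_{r-j}$. If $Z$ is an iterated commutator of $w_1,\ldots,w_j,W$, each occurring once, then
\begin{equation}
|\mu(Z)|\le C|W|\big(|B_\mu w_1|+\cdots+|B_\mu w_j|\big).\tag{4.3}
\end{equation}
For, by the Jacobi identity, $Z$ is a sum of at most $2^j$ terms $\pm\ad w_{\pi(1)}\cdots\ad w_{\pi(j)}W$, with $\pi$ a permutation. The value of $\mu$ on such a term is at most $C|W|\,|B_\mu w_{\pi(1)}|$ in modulus.

Choose, semialgebraically in $\mu$, an orthonormal basis $e_1,\ldots,e_q$ of $V_1$ such that the $B_\mu e_i$ are mutually orthogonal. Put $b_i=|B_\mu e_i|$. For a word $I=(i_1,\ldots,i_j)$ of length $|I|=j$ set
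$$e_I=[e_{i_1},[e_{i_2},\ldots,[e_{i_{j-1}},e_{i_j}]\ldots]],\qquad b_I=h+b_{i_1}+\cdots+b_{i_j}.$$

\head{Lemma~4.2}{\em Every point $(z,u)$ of $E_h(\mu)$ satisfies
\begin{equation}
|z|\le C,\qquad|B_\mu z|\le Ch,\qquad u=h\sum_{|I|=r}a_I\frac{e_I}{b_I}\quad\hbox{for some }|a_I|\le C .\tag{4.4}
\end{equation}}

\head{Proof.}Suppose first that the curve starts at the identity. Parametrize it on $[0,1]$ with $|\dot x|\le1$, and write $x=\sum x_ie_i$. Then $|x_i|\le1$, and $b_i|x_i|\le h$ by (4.1). Thus $|x_i|\le2h/(h+b_i)$ along the curve.

By the Chen--Strichartz formula \cite{St}, the $V_j$-component of the logarithm of the endpoint is a linear combination, with universal coefficients, of the integrals
$$\int_{0<\tau_1<\cdots<\tau_j<1}[\dot x(\tau_{\pi(1)}),[\dot x(\tau_{\pi(2)}),\ldots,\dot x(\tau_{\pi(j)})]\ldots]\,d\tau$$
over the permutations $\pi$. In such an integral the coefficient of $e_I$ is $\int\prod_k\dot x_{i_k}(\tau_{\pi(k)})\,d\tau$. Choose $k$ with $b_{i_k}$ maximal, and integrate first in $\tau_{\pi(k)}$. This variable ranges over an interval, so the coefficient is at most $2\sup|x_{i_k}|\le Ch/b_I$ in modulus. Hence
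$$z+u=h\sum_{1\le|I|\le r}a_I\frac{e_I}{b_I},\qquad|a_I|\le C .$$
For $|I|<r$, (4.3) gives $|B_\mu e_I|\le Cb_I$. This proves (4.4).

A start at $\exp u^0$ only adds $u^0$ to $u$. The iterated bracket maps $V_1^{\otimes r}$ onto $V_r$, and the tensors $e_{i_1}\otimes\cdots\otimes e_{i_r}$ are orthonormal. So $u^0$ is a combination of the $e_I$ with coefficients $O(h)$. As $b_I\le C$, it has the required form.\done

The factors $1/b_I$ in (4.4) may be as large as $1/h$. The next lemma shows that the vectors $e_I/b_I$ are nevertheless no worse than logarithmic derivatives. It is a quantitative form of the differentiation argument by which the stabilizer of a generic linear form is shown to be commutative \cite{DV}. For $w\in V_r$ we write $(d\mu)(w)=\sum_kw_k\,d\mu_k$.

\head{Lemma~4.3}{\em For $|I|=r$ we have $|\mu(e_I)|\le Cb_I$. Moreover, there are finitely many semialgebraic functions $f_\sigma$, $c_{I\sigma}$ of $(\mu,h)$, with $h\le f_\sigma\le C$ and $|c_{I\sigma}|\le C$, having the following property. If $h$ is fixed and $\mu$ is a semialgebraic function on a set $\Sigma\subset\R^n$, then almost everywhere on $\Sigma$
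\begin{equation}
\frac{(d\mu)(e_I)}{b_I}=\sum_\sigma c_{I\sigma}\,d\log f_\sigma\qquad(|I|=r).\tag{4.5}
\end{equation}}

\head{Proof.}Write $e_i=\sum_le_{il}X_l$. Let $e_I^{kl}$ be the commutator $e_I$ with its $k$-th entry replaced by $X_l$. By (4.3), with $j=r-1$, the functions
$$p_I=\mu(e_I)/b_I,\qquad p_I^{kl}=\mu(e_I^{kl})/b_I$$
are bounded. After composition with $\mu$, all our functions are semialgebraic on $\Sigma$, hence differentiable almost everywhere. Differentiating $\mu(e_I)=p_Ib_I$, we obtain
$$\frac{(d\mu)(e_I)}{b_I}=dp_I+p_I\,d\log b_I-\sum_{k,l}p_I^{kl}\,de_{i_kl}.$$
We have $h\le b_I\le C$. If $f$ is one of the bounded functions $p_I$, $e_{il}$, choose a constant $C'$ with $f+C'\ge M$ and write $df=(f+C')\,d\log(f+C')$.\done

\head{Proposition~4.4}{\em We have
\begin{equation}
\big|\{\mu:\ |\mu|\le M,\ R_h(\mu)>\beta\}\big|\le C\lambda_h\,h/\beta .\tag{4.6}
\end{equation}
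Under either hypothesis of Theorem~{\rm4.1(ii)}, $R_h(\mu)\le Ch$ for all $|\mu|=1$.}

\head{Proof.}Apply (4.5) to the identity map of the cube $|\mu|\le M$. With (4.4) this gives, almost everywhere,
$$R_h(\mu)\le Ch\sum_{|I|=r}\frac{|e_I|}{b_I}\le Ch\sum_{\sigma,k}\Big|\frac{\partial\log f_\sigma}{\partial\mu_k}\Big| .$$
Apply (4.2) to $f_\sigma$ and the coordinates $\mu_i$, $i\ne k$. It shows that the integral of the right hand side is at most $Ch\lambda_h$, and (4.6) follows.

For the second assertion, let $|\mu|=1$ and $|I|=r$. By (4.4) it suffices to show that either $e_I=0$ or $b_I\ge c>0$. If $q=2$, then $e_I=0$ unless both letters occur in $I$, and $b_1+b_2\ge c$ by compactness.

If the rank is constant, the non-zero $b_i$ are bounded below, again by compactness. Suppose that $b_i=0$ for every letter $i$ of $I$. The kernels of the maps $B_{\mu'}|_{V_1}$ form a smooth vector bundle over $V_r^*\setminus\{0\}$. Extend these $e_i$ to smooth unit sections $\tilde e_i(\mu')$ near $\mu$. By (4.3), $\mu'(\tilde e_I(\mu'))=0$ identically. Differentiating at $\mu$ in a direction $\nu$, we get $\nu(e_I)=-\mu(\partial_\nu\tilde e_I)$. Each term of $\partial_\nu\tilde e_I$ has $r-1$ entries in the kernel of $B_\mu$, so the right hand side vanishes by (4.3). Since $\nu$ is arbitrary, $e_I=0$.\done

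\head{Proposition~4.5}{\em Let $\Sigma(h,\beta)$ be the set of points of $\bigcup_{|\mu|=1}E_h(\mu)$ with $|u|\le\beta$. Then
\begin{equation}
|\Sigma(h,\beta)|\le C\lambda_h^m\,h^{\rho+1}\beta^{\max(m-1-\rho,\,0)} .\tag{4.7}
\end{equation}}

\head{Proof.}Note that $E_h(-\mu)=E_h(\mu)$. Up to sign, the set $|\mu|=1$ is covered by finitely many semialgebraic patches with two properties. On each patch one fixed coordinate of $\mu$ equals $1$, and one fixed $\rho\times\rho$ minor of $B_\mu$ is bounded away from zero. It suffices to treat one patch, on which, say, $\mu_1=1$.

Let $\Sigma$ be the set of all $(z,u)$ with $|u|\le\beta$ such that (4.4) holds for some $\mu$ in the patch. By Lemma~4.2 it suffices to bound $|\Sigma|$. This set is semialgebraic, jointly with $h$ and $\beta$. Select $\mu$ and the $a_I$ in (4.4) as semialgebraic functions of $(z,u,h,\beta)$. For fixed $h,\beta$ we work on an open subset of full measure in $\Sigma$ on which all the functions below are $C^2$.

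Consider on $\Sigma$ the one-form
$$\theta=\sum_k\mu_k\,du_k=d\big(\mu(u)\big)-(d\mu)(u).$$
By (4.4) and Lemma~4.3, $\mu(u)/h$ is bounded, and $(d\mu)(u)=h\sum_{I,\sigma}a_Ic_{I\sigma}\,d\log f_\sigma$. Adjoin $\mu(u)/h+C'$, with $C'$ large, to the list of the $f_\sigma$. We obtain
\begin{equation}
\theta=h\sum_\sigma\gamma_\sigma\,d\log f_\sigma,\qquad d\theta=h\sum_\sigma d\gamma_\sigma\wedge d\log f_\sigma,\tag{4.8}
\end{equation}
where the $\gamma_\sigma$ are bounded and semialgebraic, and $h\le f_\sigma\le C$.

We now express the volume form through $\theta$. Write $z=(z',z'')$, where $z'\in\R^\rho$ corresponds to the columns of the chosen minor. Let $y\in\R^\rho$ consist of the components of $B_\mu z$ corresponding to its rows, so that $|y|\le Ch$. Differentiate $y$ and invert the minor. Each $dz'_i$ becomes a combination, with bounded coefficients, of the differentials of $y$, $z''$ and $\mu_2,\ldots,\mu_m$. Hence the volume form $dz'\wedge dz''\wedge du$ is a combination, with bounded coefficients, of the forms
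\begin{equation}
dy_{J'}\wedge dz''\wedge d\mu_J\wedge du,\qquad J\subset\{2,\ldots,m\},\quad|J|+|J'|=\rho .\tag{4.9}
\end{equation}
Here $du=du_1\wedge\cdots\wedge du_m$, $d\mu_J=\bigwedge_{k\in J}d\mu_k$, and so on.

Put $j=|J|$ and $J^c=\{2,\ldots,m\}\setminus J$. Since $d\theta=\sum_{k\ge2}d\mu_k\wedge du_k$, we have
$$(d\theta)^j\wedge du_{J^c}=\pm j!\,d\mu_J\wedge du_2\wedge\cdots\wedge du_m .$$
On multiplying by $\theta$, only its term $du_1$ survives. Therefore
\begin{equation}
d\mu_J\wedge du=\pm\frac1{j!}\,\theta\wedge(d\theta)^j\wedge du_{J^c}.\tag{4.10}
\end{equation}
Substitute (4.8) and (4.10) in (4.9). The result is $h^{j+1}$ times a combination, with bounded coefficients, of forms to which (4.2) applies. Each of them contains $j+1$ logarithmic differentials, $\rho-j$ differentials of components of $y$, and $m-1-j$ differentials of components of $u$. The other factors are differentials of bounded functions. So the integral of the absolute value of (4.9) is at most
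$$Ch^{j+1}\lambda_h^{j+1}h^{\rho-j}\beta^{m-1-j}.$$
As $j\le\min(\rho,m-1)$, this proves (4.7).\done

\head{Proof of Theorem~4.1.}Fix $0<\eps<1/2$, let $t$ be large, and put $\Lambda=t^\eps$. Choose a smooth $\zeta\ge0$, supported in $|\mu|\le1$, whose translates by $\mathbb Z^m$ add up to $1$. Set
$$\psi_\nu(\mu)=\zeta(t(\mu-\nu)),\qquad\nu\in t^{-1}\mathbb Z^m .$$
Since $\phi$ is a Schwartz function, $\sum_{|\nu|>\Lambda}\psi_\nu(U)v_n$ is negligible on the whole of $G$. From now on $|\nu|\le\Lambda$ and $n\le t$. The number of these $\nu$ is polynomial in $t$, so negligible errors may be summed over them.

\smallskip
\emph{Confinement.} Let $Y\in V_{r-1}$, and let $\widetilde Y$ be the corresponding right-invariant field. Since ${\rm Ad}(g)Y=Y+[x,Y]$, the field $Y-\widetilde Y$ is the $u$-derivative in the direction $[x,Y]$. (This identity also underlies the weighted estimates in \cite{HZ,M1}.) Applying (2.3) to the terms of $(Y-\widetilde Y)^N$, we get
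\begin{equation}
\big\||B_\mu x|^N\widehat v_n\big\|_2\le C_N .\tag{4.11}
\end{equation}
It follows that $\psi_\nu(U)v_n$ is negligible off
$$\Gamma=\{|B_\nu x|\le2\Lambda\}.$$
To see this, note that $\psi_\nu(U)$ commutes with functions of $x$. On the region $|x|>2t$ we use (2.2). On the region $|x|\le2t$ outside $\Gamma$ we use (4.11), since there $|B_\mu x|\ge2\Lambda-C\ge\Lambda$ for $\mu\in\supp\psi_\nu$.

The modulus of the convolution kernel of $\psi_\nu(U)$ is $t^{-m}|\check\zeta(u/t)|$. Hence $\psi_\nu(U)\phi$ is negligible off
$$S=\{\exp(u^0)g':\ u^0\in V_r,\ |u^0|\le\Lambda t,\ |g'|\le\Lambda\}.$$
Take a curve as in Proposition~2.3, starting at $\exp(u^0)g'$, and precede it by a shortest curve from $\exp u^0$ to that point. The whole curve has length at most $2t$, and $|B_\nu x|\le C\Lambda^2$ along it. Now apply $\delta_{1/(2t)}$. Since $r\ge2$, this takes $u^0$ to a vector of norm at most $\Lambda/t$. So, for a suitable constant $C_0\ge1$, Proposition~2.3 shows that
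\begin{equation}
\psi_\nu(U)v_n\ \hbox{ is negligible off }\ \delta_{2t}E_h(\bar\nu),\qquad\bar\nu=\nu/\Lambda,\quad h=C_0\Lambda/t<1 .\tag{4.12}
\end{equation}

\smallskip
\emph{Summation.} Put $\kappa=\min(m,\rho+2)$ in case (i), and $\kappa=m$ in case (ii). We divide the $\nu$ into $O(\log^2t)$ classes. For each class, let $\psi$ be the sum of its $\psi_\nu$, let $\Omega$ be the union of their supports, and let $E$ be the union of the sets $\delta_{2t}E_h(\bar\nu)$. We shall prove that
\begin{equation}
|E|\,|\Omega^*|\le Ct^Q\Lambda^mh^\kappa(\log t)^{m+1}.\tag{4.13}
\end{equation}

The first class consists of the $\nu$ with $|\bar\nu|\le2h$. Here $|E|\le Ct^Q$ and $|\Omega^*|\le C(\Lambda h)^m$, so (4.13) holds.

For any other $\nu$, let $\omega$ be the power of $2$ with $\omega\le|\bar\nu|<2\omega$. Then $h<\omega\le1$. Put $h'=h/\omega<1$, and note that
\begin{equation}
E_h(\bar\nu)\subset E_{h'}(\bar\nu/\omega)\subset E_{h'}(\bar\nu/|\bar\nu|).\tag{4.14}
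\end{equation}
Let $\beta\in\{h',2h',4h',\ldots\}$ be determined by $\beta/2<R_{h'}(\bar\nu/\omega)\le\beta$. Then $h'\le\beta\le C$. We classify $\nu$ by the pair $(\omega,\beta)$. By (4.14), $E\subset\delta_{2t}\Sigma(h',\beta)$, and Proposition~4.5 gives
\begin{equation}
|E|\le Ct^Q(h')^{\rho+1}\beta^{\max(m-1-\rho,\,0)}(\log t)^m .\tag{4.15}
\end{equation}

Write a point of $\Omega^*$ as $\Lambda\omega\mu$. For some $\nu$ in the class and some $1\le a\le2^r$ we have $|\mu-a\bar\nu/\omega|\le2^rh'$. In particular $|\mu|\le3\cdot2^r$. Since $|x|\le1$ on the curves in (4.1), it follows that $E_{h'}(\bar\nu/\omega)\subset E_{C_1h'}(\mu)$, with $C_1$ depending only on $G$ and $L$. Thus $R_{C_1h'}(\mu)>\beta/2$. By Proposition~4.4, with $M$ large enough,
\begin{equation}
|\Omega^*|\le C(\Lambda\omega)^m\frac{h'}\beta\log t .\tag{4.16}
\end{equation}

Multiply (4.15) and (4.16). If $m\le\rho+1$, use
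$$\omega^m\frac{h'}\beta(h')^{\rho+1}\le(\omega h')^m=h^m .$$
If $m\ge\rho+2$, use
$$\omega^m(h')^{\rho+2}\beta^{m-2-\rho}\le C(\omega h')^{\rho+2}=Ch^{\rho+2}.$$
This proves (4.13) in case (i). In case (ii), (4.14) and the second part of Proposition~4.4 give $|E|\le Ct^Q(h')^m$. Also $|\Omega^*|\le C(\Lambda\omega)^m$, so (4.13) holds again.

By (4.12), Proposition~2.4 applies to every class. Summing over the classes, we find for packets of degree $t$ that
$$\|K_F\|_{L^1(|g|\le2t)}\le Ct^{(Q-\kappa)/2}\Lambda^m(\log t)^{(m+5)/2}.$$
Since $\eps$ is arbitrary, $Q-\kappa$ is admissible by Proposition~2.2.\done

\head{Remark~4.6}For $h=0$ the curves satisfying (4.1) with $\mu\ne0$ are abnormal curves of $G$. The exponent $\rho+1\ge3$ in (4.7) is a quantitative relative of the results on the codimension of the abnormal set in step two (see \cite{OV}). Proposition~4.4 says that for most $\mu$ the confined curves almost miss the last layer. A similar loss of one step is known for limits of length minimizers \cite{HL}. Estimates for algebraic functions of $\mu$ were used in \cite{MM2}, through explicit formulas which are special to step two.

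\section{Illustrations and examples}

Theorems~3.1 and 4.1 hold for every choice of the basis $X_1,\ldots,X_q$, and so does everything in this section.

\head{Example~5.1}{\em Sums of two squares.}

Let $q=2$. Then $\cos(t\sL)$ is the propagator $\cos\big(\sqrt{A^2+B^2}\,t\big)$ of \cite{K}, with $A=-iX_1$ and $B=-iX_2$. By Theorem~4.1(ii), the number $Q-m$ is admissible, whatever the step. For the free nilpotent groups on two generators of steps $3$, $4$ and $5$, this lowers the bound for $2\varsigma(L)$ from $10$, $22$, $52$ to $8$, $19$, $46$.

Consider next, in $\R^{r+1}$, the vector fields
$$X_1=\frac\partial{\partial x},\qquad X_2=\sum_{j=0}^{r-1}\frac{x^j}{j!}\frac\partial{\partial u_j}.$$
They define the model filiform group of step $r$, with $d=r+1$ and $Q=1+r(r+1)/2$. Theorem~3.1 applies, and
\begin{equation}
\varsigma(L)=\frac{r+1}2 .\tag{5.1}
\end{equation}
Thus the threshold grows linearly with the step, while $Q/2$ grows quadratically. The cases $r=2$ and $r=3$ are the theorems of \cite{He,MS1} for the first Heisenberg group and of \cite{HY} for the Engel group. The wave estimate holds for $\alpha>(r+1)|1/p-1/2|$, and $\alpha\ge r|1/p-1/2|$ is necessary by \cite{MMN}.

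\head{Example~5.2}{\em Groups of step two.}

Here $Q-m=d$. Theorem~4.1 and (1.1) give
\begin{equation}
\varsigma(L)=d/2\quad\hbox{if $m\le\rho+2$, or if $B_\mu$ has constant rank for $\mu\ne0$.}\tag{5.2}
\end{equation}
The first condition holds whenever $m\le4$. It therefore holds whenever $d\le8$, because $m\ge5$ forces $q\ge4$.

The second condition holds on M\'etivier groups, where $B_\mu$ is invertible. It holds also on the Heisenberg--Reiter groups. For these, $V_1=\R^{m\times k}\times\R^k$ and $[(P,y),(P',y')]=Py'-P'y$, so that $B_\mu$ has rank $2k$. There the threshold was known for suitable sub-Laplacians \cite{M2}, and (5.2) gives it for all of them.

Finally, a two-step group is given by the $m$-dimensional space $\{B_\mu\}$ of skew-symmetric $q\times q$ matrices. For $c\equiv q\pmod2$, the complex skew-symmetric matrices of corank at least $c$ form a cone of codimension $c(c-1)/2$. A Zariski generic $m$-dimensional space meets this cone only at $0$ if $c(c-1)\ge2m$. Hence generically $\rho>q-1-\sqrt{2m}$. In particular, $\varsigma(L)=d/2$ on a generic two-step group with $q\ge m+\sqrt{2m}$.

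\head{Example~5.3}{\em Bochner--Riesz means.}

The function $(1-\lambda^2)_+^\gamma$ is in $H^s$ for $s<\gamma+1/2$, and it is smooth and even near $0$. If $D$ is admissible, it follows that the means $(1-L/R^2)_+^\gamma$, $R>0$, are uniformly bounded on $L^p(G)$, $1\le p\le\infty$, for $\gamma>(D-1)/2$. On every non-commutative stratified group, $\gamma>(Q-2)/2$ is therefore enough. On the groups of Theorem~3.1 and of (5.2), the Euclidean condition $\gamma>(d-1)/2$ is enough.

\end{document}
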